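\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Om}{\Omega}
\newcommand{\Os}{\Omega^{\sharp}}
\newcommand{\us}{u^{\sharp}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSH}{\mathcal{PSH}_0}
\newcommand{\mn}{\mathfrak m_n}
\newcommand{\Ca}{\operatorname{Cap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1:}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\allowdisplaybreaks
\title[The best Moser-Trudinger constant]{The best constant in the Moser-Trudinger inequality for the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

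\begin{abstract}
We find the best constant in the critical Moser-Trudinger inequality for pluri-subharmonic functions, and determine all cases of equality. The inequality holds on every bounded hyperconvex domain, with the size of the domain measured by its transfinite diameter. In dimension $n\ge2$ it cannot be measured by the volume. The proof rests on a symmetrization theorem for the complex Monge-Amp\`ere operator which requires no invariance of the function or of the domain.
\end{abstract}

\maketitle

\section{Introduction}

Sharpening an embedding theorem of Trudinger \cite{Tr}, Moser \cite{M} proved that on a bounded domain $\Om\subset\R^{n+1}$,
$$\int_\Om \exp\Big(a_n\frac{|u|^{\frac{n+1}n}}{\|\nabla u\|_{L^{n+1}}^{\frac{n+1}n}}\Big)\le \mn|\Om|\qquad\forall\ u\in W_0^{1,n+1}(\Om)\setminus\{0\},$$
where $a_n=(n+1)|S^n|^{1/n}$ is optimal. Schwarz symmetrization identifies the best constant as the finite number
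\begin{equation}\label{moser}
\mn=\sup\Big\{\int_0^\infty e^{|y(x)|^{\frac{n+1}{n}}-x}\,dx\ \Big|\ y(0)=0,\ \int_0^\infty|y'|^{n+1}\,dx\le1\Big\}.
\end{equation}
Carleson and Chang \cite{CC} showed that this supremum is attained. We call a nonnegative maximizer a {\it Carleson-Chang function}. In this paper we obtain an equally precise result for the complex Monge-Amp\`ere equation.

Let $\Om\subset\C^n$ be a bounded hyperconvex domain. Denote by $\PSH(\Om)$ the set of pluri-subharmonic functions $u\in C(\bar\Om)$, $u\not\equiv0$, with $u=0$ on $\p\Om$. We take $dd^c=\frac{i}{\pi}\p\bar\p$, so that $(dd^c\log|z|)^n=\delta_0$, and put
$$E_p(u)=\int_\Om(-u)^p(dd^cu)^n,\qquad p>0.$$
Let $\tau(\Om)$ be the Fekete-Leja transfinite diameter of $\Om$, normalized so that a ball of radius $r$ has $\tau=r$ (see Section 2), and let
$$\Os=\{z\in\C^n\ |\ |z|<\tau(\Om)\}.$$
If $\Om$ lies in a ball $B_R$, then $|\Os|\le|B_R|$. An {\it ellipsoid} is a set $\{q<1\}$, where $q(z)=\langle H(z-c),z-c\rangle$ and $H$ is a positive definite Hermitian matrix. For an ellipsoid, $|\Os|=|\Om|$.

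\begin{theo}\label{main}
For every $u\in\PSH(\Om)$ with $E_1(u)<\infty$,
\begin{equation}\label{MT}
\int_\Om\exp\Big(2n\frac{(-u)^{\frac{n+1}{n}}}{E_1(u)^{\frac1n}}\Big)\le\mn|\Os|.
\end{equation}
\begin{enumerate}
\item Equality holds if and only if $\Om=\{q<1\}$ is an ellipsoid and $u$ is a positive multiple of $-y(-n\log q)$ for a Carleson-Chang function $y$. In particular $\mn$ is the best constant, it is attained on the ball, and all extremals on the ball are radial.
\item On no $\Om$ does the integral stay bounded if $2n$ is increased.
\item If $n\ge2$, the right hand side cannot be replaced by $C|\Om|$ with $C$ independent of $\Om$, even if $2n$ is replaced by an arbitrarily small positive number.
\item If $\Om$ is balanced, with continuous Minkowski function, the supremum of the left hand side lies between $|\Os|$ and $\mn|\Os|$.
\end{enumerate}
\end{theo}

Theorem \ref{MTp} below gives the inequality for every energy $E_p$, $p>0$, at the optimal exponent. For $p\ge1$ the best constant is again $\mn$.

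Inequalities of this type go back to Aubin \cite{Au}; see \cite{Ce19,GKY} for weaker forms on domains. Wang, Wang and Zhou \cite{WWZ} used a gradient flow to bound the integral in \eqref{MT}, with a small coefficient in place of $2n$ and a constant depending on $\operatorname{diam}(\Om)$. Berman and Berndtsson proved such a bound for every coefficient less than $2n$, and showed that $2n$ cannot be exceeded \cite{BB22}. They also proved \eqref{MT} for $S^1$-invariant functions on the ball \cite{BB14}. The closest result to ours is due to Deng, Wang, Wang and Zhou \cite{DWWZ}. By classifying the solutions of the mean field equation on the ball (see also Chen and Ma \cite{CM}), they reached the critical coefficient $2n$ on smooth strictly pseudo-convex domains $\Om\Subset B_R$, with the bound $C_ne^{1+\frac12+\dots+\frac1n}|B_R|$. Thus the critical coefficient for $p=1$, and assertion (2), were known. What is new in Theorem \ref{main} is the best constant, the extremals, and the dependence on the domain.

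The obstacle has been the lack of a symmetrization for pluri-subharmonic functions; this problem is discussed in \cite[Section 10]{Bl} and \cite{AC}. Our main tool is such a symmetrization. For $u\in\PSH(\Om)$ and $s\ge0$ denote
$$\Om_s=\{u<-s\},\qquad M_u(s)=\int_{\Om_s}(dd^cu)^n.$$

\begin{theo}\label{sym}
For every $u\in\PSH(\Om)$ there is a radial function $\us\in\PSH(\Os)$ with $M_{\us}=M_u$, and hence $E_p(\us)=E_p(u)$ for all $p$. For $0\le s<\max(-u)$ we have
\begin{equation}\label{comp}
|\{u<-s\}|\le|\{\us<-s\}|=|\Os|\exp\Big(-2n\int_0^s\frac{dr}{M_u(r)^{1/n}}\Big).
\end{equation}
Equality holds for all such $s$ if and only if $\Om=\{q<1\}$ is an ellipsoid and $u$ is a function of $q$.
\end{theo}

Theorem \ref{sym} also gives a Talenti comparison principle, and the volume-capacity and Brezis-Merle inequalities with their best constants. The idea of symmetrizing with respect to a set function adapted to the operator is familiar from real Hessian equations, where one uses quermassintegrals \cite{Ts}. Here the transfinite diameter takes their place.

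The paper is organized as follows. In Section 2 we prove two isoperimetric type inequalities for the transfinite diameter. In Section 3 we combine them to prove Theorem \ref{sym}, and derive its first consequences. Theorem \ref{main} is proved in Section 4. Standard facts of pluripotential theory are used as in \cite{Kl,GZ}.

\section{Isoperimetric type inequalities}

Let $N_k=\binom{n+k}{n}$ be the number of monomials of degree at most $k$, and let $l_k=\frac{n}{n+1}kN_k$ be the sum of their degrees. For a compact set $K\subset\C^n$ put
$$W_k(x_1,\dots,x_{N_k})=\det(x_j^\alpha)_{|\alpha|\le k,\ j\le N_k},\qquad \Delta_k(K)=\max_{K^{N_k}}|W_k|,$$
$$\tau(K)=\lim_{k\to\infty}\big(\Delta_k(K)/\Delta_k(\bar B_1)\big)^{1/l_k}.$$
Here $B_r$ is the ball of radius $r$ about $0$, and the limit exists by \cite{Za}. For a bounded open set, $\tau$ is the supremum over its compact subsets. An affine map $z\mapsto Az+c$ multiplies $W_k$ by $(\det A)^{l_k/n}$, and so multiplies $\tau$ by $|\det A|^{1/n}$. We write $\omega_n=|B_1|$.

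Our first inequality extends P\'olya's inequality between area and logarithmic capacity to $\C^n$.

\begin{theo}\label{polya}
If $K\subset\C^n$ is compact, or bounded and open, then
\begin{equation}\label{iso}
|K|\le\omega_n\tau(K)^{2n}.
\end{equation}
If equality holds for a nonempty open set $U$, then there is an ellipsoid $Q\supset U$ with $|Q\setminus U|=0$.
\end{theo}

We symmetrize along complex lines. This was done for the determinant of $n$ vectors by Saroglou and Wannerer \cite{SW}, and P\'olya's inequality was applied on slices in \cite{ACKPZ}. The point here is that $W_k$ is homogeneous along parallel lines for every $k$.

We first recall the planar case, with the proof of Ahlfors and Beurling (cf. \cite[Section 5.3]{Ra}), since we need the case of equality. Let $c(F)$ denote the (inner) logarithmic capacity of $F\subset\C$.

\begin{lem}\label{plane}
If $F\subset\C$ is compact, or bounded and open, then $|F|\le\pi c(F)^2$. If equality holds and $|F|>0$, then $F$ is a disc up to a null set.
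\end{lem}

\begin{proof}
Assume $|F|>0$. The function $f(z)=\int_F(z-\zeta)^{-1}dA(\zeta)$ is continuous, and $zf(z)\to|F|$ at infinity. For compact $F$ with Green function $g_F$, the maximum principle for $\log|f|+g_F$ gives $|F|\le c(F)\max|f|$. This extends to open $F$ by exhaustion. After a rigid motion, $\max|f|=\int_F\re(1/\zeta)\,dA$. The sets $\{\re(1/\zeta)>t\}$, $t>0$, are discs. Among sets of area $|F|$ the integral is therefore largest exactly for one of these discs, up to null sets, and its value there is $\sqrt{\pi|F|}$.
\end{proof}

\noindent{\it Proof of Theorem \ref{polya}.} The proof has four steps.

\step1 Let $P$ be a homogeneous polynomial of degree $d$ on $\C^N$, and let $F_1,\dots,F_N\subset\C$ be nonempty compact sets. We show that
\begin{equation}\label{hom}
|P(\xi)|\le\|P\|:=\max_{F_1\times\dots\times F_N}|P|\qquad\text{if } |\xi_j|\le c(F_j)\text{ for all }j.
\end{equation}
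Replacing $F_j$ by its closed $\eps$-neighbourhood, we may assume $c(F_j)>0$. By Siciak's product formula \cite[Theorem 5.1.8]{Kl}, the extremal function of the product is $\max_jg_{F_j}(\zeta_j)$. Hence
$$t^d|P(\xi)|=|P(t\xi)|\le\|P\|\exp\big(d\max_jg_{F_j}(t\xi_j)\big),\qquad t>0.$$
Since $g_{F_j}(\zeta)=\log|\zeta|-\log c(F_j)+o(1)$ at infinity, we have $g_{F_j}(t\xi_j)\le\log t+o(1)$ as $t\to\infty$. This proves \eqref{hom}.

\step2 Let $K$ be compact and $e$ a unit vector. For $w\in e^\perp$ put $K_w=\{\zeta\in\C\ |\ w+\zeta e\in K\}$, and define
$$S_eK=\{w+\zeta e\ |\ w\in e^\perp,\ K_w\ne\emptyset,\ |\zeta|\le c(K_w)\}.$$
This set is compact, because $c(K_w)$ is upper semi-continuous in $w$. If $K\subset\bar B_r$, then $S_eK\subset\bar B_r$. We claim that
\begin{equation}\label{steiner}
|S_eK|=\int_{e^\perp}\pi c(K_w)^2\,dw\ge|K|,\qquad \Delta_k(S_eK)\le\Delta_k(K).
\end{equation}
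The first inequality is Lemma \ref{plane}. For the second we may take $e=(0,\dots,0,1)$, since $|W_k|$ is unitarily invariant. Given points $w_j+\xi_je\in S_eK$, let
$$P(\zeta)=W_k(w_1+\zeta_1e,\dots,w_{N_k}+\zeta_{N_k}e).$$
All entries in the row indexed by $\alpha$ are homogeneous of degree $\alpha_n$ in $\zeta$. So $P$ is homogeneous, and \eqref{hom} with $F_j=K_{w_j}$ gives $|P(\xi)|\le\Delta_k(K)$.

\step3 We prove \eqref{iso}. It suffices to consider compact $K$ with $|K|>0$. Fix $k$, and let $\mathcal K$ be the family of compact sets $L$ with $|L|\ge|K|$ and $\Delta_k(L)\le\Delta_k(K)$. It is preserved by each $S_e$. It is closed in the Hausdorff metric, in which $\Delta_k$ is continuous and the volume is upper semi-continuous. Hence there is a smallest $\rho>0$ such that $\bar B_\rho$ contains some $L\in\mathcal K$.

We claim that $\p B_\rho\subset L$. Otherwise $L$ misses a nonempty relatively open set $\Gamma\subset\p B_\rho$. A compact subset of a closed disc which has the same capacity as the disc contains the boundary circle, by uniqueness of the equilibrium measure. Therefore, for any compact $L'\subset\bar B_\rho$,
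\begin{equation}\label{circle}
z\in S_eL'\cap\p B_\rho\quad\Longrightarrow\quad(z+\C e)\cap\p B_\rho\subset L'.
\end{equation}
Let $\Gamma_e$ be the set of $z\in\p B_\rho$ for which $z+\C e$ meets $\Gamma$. It is the orbit of $\Gamma$ under the unitary maps fixing $e^\perp$ pointwise, so it is open. These sets cover the sphere, and we choose a finite subcover $\Gamma_{e_1},\dots,\Gamma_{e_J}$. By \eqref{circle}, symmetrization adds no point of the sphere, and $S_eL'$ misses $\Gamma_e$ whenever $L'$ misses $\Gamma$. Thus $S_{e_J}\cdots S_{e_1}L\in\mathcal K$ misses the whole sphere. This contradicts the choice of $\rho$.

By the claim and the maximum principle,
$$\Delta_k(K)\ge\Delta_k(L)\ge\Delta_k(\bar B_\rho)=\rho^{l_k}\Delta_k(\bar B_1).$$
Since $\omega_n\rho^{2n}\ge|L|\ge|K|$, we obtain \eqref{iso} on letting $k\to\infty$.

\step4 Suppose that $U$ is open and $|U|=\omega_n\tau(U)^{2n}$. For compact $K\subset U$, \eqref{iso} and \eqref{steiner} give
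$$\int_{e^\perp}\pi c(K_w)^2\,dw\le\omega_n\tau(S_eK)^{2n}\le\omega_n\tau(U)^{2n}=\int_{e^\perp}|U_w|\,dw.$$
Let $K$ exhaust $U$. By Lemma \ref{plane}, for every $e$, almost every nonempty slice $U_w$ is a disc up to a null set.

Let $Q$ be the largest open set with $|Q\setminus U|=0$, so that $U\subset Q\subset\bar U$. Suppose $z+B_\eps$ and $z'+B_\eps$ lie in $Q$, and take $e$ parallel to $z'-z$. On almost every line of direction $e$ meeting these balls, $U$ covers almost all of the two discs cut out by the balls, and hence almost all of their convex hull. By Fubini's theorem, $[z,z']+B_\eps\subset Q$. So $Q$ is convex.

It follows that in each direction almost every nonempty slice of $Q$ is a disc. Parallel slices of the convex body $\bar Q$ through its interior vary continuously, and every other nonempty slice is a limit of these. Hence every complex line which meets $\bar Q$ does so in a disc or a point. By a theorem of Arocha, Bracho and Montejano \cite[Theorem 3.1]{ABM}, a convex body with this property is a complex ellipsoid. \hfill$\square$

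\medskip

The second inequality bounds the growth of $\tau$ along sublevel sets. Let $u\in\PSH(\Om)$, $m=\max(-u)$ and $M=M_u$. The function $M$ is non-increasing and right continuous. On $(0,m)$ it is finite, and it is positive by the comparison principle.

\begin{theo}\label{growth}
For $0\le s<m$,
$$\log\frac{\tau(\Om)}{\tau(\Om_s)}\ge\int_0^s\frac{dr}{M(r)^{1/n}}.$$
\end{theo}

This is a relative of the Alexander-Taylor inequality \cite{AT}, and it plays the part taken in \cite{DWWZ} by a comparison of capacities at different levels. The proof uses maximal subextensions, as in \cite{CZ}.

We recall what we need from Berman and Boucksom \cite{BBo}. Let $\mathcal L^+$ be the set of pluri-subharmonic functions $v$ on $\C^n$ with $v-\log^+|z|$ bounded. There is a functional $I$ on $\mathcal L^+$ with
\begin{equation}\label{I}
I(v)-I(v')=\frac1{n+1}\sum_{j=0}^n\int(v-v')(dd^cv)^j\wedge(dd^cv')^{n-j},
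\end{equation}
and each measure in this sum has mass $1$. The functional $I$ is non-decreasing and concave, so that
\begin{equation}\label{concave}
I(v')-I(v)\le\int(v'-v)(dd^cv)^n.
\end{equation}
For a non-pluripolar compact set $K$ and $\phi\in C(K)$, let $P_K\phi\in\mathcal L^+$ be the upper semi-continuous regularization of $\sup\{v\in\mathcal L^+\ |\ v\le\phi\text{ on }K\}$. Then $P_K\phi\le\phi$ in the interior of $K$, and on $K$ outside a pluripolar set. The measure $(dd^cP_K\phi)^n$ is carried by $\{z\in K\ |\ P_K\phi=\phi\}$. Finally, with $V_K=P_K0$, Rumely's formula \cite{Ru}, in the form of \cite[Corollary A]{BBo}, reads
\begin{equation}\label{rumely}
I(V_{K'})-I(V_K)=\frac n{n+1}\log\frac{\tau(K)}{\tau(K')}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{growth}]
Denote $K_a=\{u\le-a\}$. It suffices to show that
\begin{equation}\label{ab}
\log\frac{\tau(K_a)}{\tau(K_b)}\ge\frac{b-a}{M(a)^{1/n}},\qquad0<a<b<m.
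\end{equation}
Indeed, we can then sum over partitions of $[\eps,s]$, use $K_\eps\subset\Om$ and $\Om_s\subset K_s$, and let the mesh and $\eps$ tend to zero.

Let $h=\max\{\frac{u+a}{b-a},-1\}$. Then $-1\le h\le0$ on $K_a$, with $h=-1$ on $K_b$ and $h=0$ on $K_a\setminus\Om_a$. By Stokes' theorem,
$$C:=\int_{\Om_a}(dd^ch)^n=\frac{M(a)}{(b-a)^n}.$$
For $t\ge0$ put $v_t=P_{K_a}(th)$. In $\Om_a$ both $v_t$ and $th$ are pluri-subharmonic and $v_t\le th$. Demailly's inequality $(dd^c\max\{v,v'\})^n\ge\mathbf 1_{\{v\ge v'\}}(dd^cv)^n$ shows that $(dd^cv_t)^n\le t^n(dd^ch)^n$ on the contact set, and hence in all of $\Om_a$. For $0\le t'<t$, \eqref{concave} now gives
$$I(v_{t'})-I(v_t)\le(t-t')\int_{\Om_a}(-h)(dd^cv_t)^n\le(t-t')\,t^nC.$$
Summing over finer and finer partitions of $[0,T]$, we get
$$I(v_0)-I(v_T)\le\frac{CT^{n+1}}{n+1}.$$
On the other hand, $v_0=V_{K_a}$ and $v_T\le V_{K_b}-T$. So by \eqref{rumely},
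$$\frac n{n+1}\log\frac{\tau(K_a)}{\tau(K_b)}\ge T-\frac{CT^{n+1}}{n+1}.$$
The choice $T=C^{-1/n}$ gives \eqref{ab}.
\end{proof}

\section{Symmetrization and Brezis-Merle type inequalities}

Let $f$ be convex and non-decreasing, and let $G=\log|z|$ or, more generally, the pluricomplex Green function of a hyperconvex domain. We will use the standard formula \cite[Chapter III, \S5]{De}
\begin{equation}\label{radial}
\int_{\{G<t\}}(dd^cf(G))^n=f'(t-)^n.
\end{equation}

\noindent{\it Proof of Theorem \ref{sym}.}

\step1 We construct $\us$ and prove \eqref{comp}. The function
$$x(s)=2n\int_0^sM(r)^{-1/n}\,dr,\qquad0\le s<m,$$
is convex and strictly increasing. Let $\sigma$ be its inverse, extended by the value $m$ if $x(m-)<\infty$. Then $\sigma$ is continuous, concave and non-decreasing on $[0,\infty)$, with $\sigma(0)=0$ and $\sigma(\infty)=m$. Its right derivative satisfies
\begin{equation}\label{sigma}
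2n\,\sigma'(x(s))=M(s)^{1/n}.
\end{equation}
Define
$$\us(z)=-\sigma\Big(2n\log\frac{\tau(\Om)}{|z|}\Big).$$
Then $\us\in\PSH(\Os)$, and $M_{\us}=M$ by \eqref{radial} and \eqref{sigma}. Moreover,
\begin{equation}\label{Ep}
E_p(u)=p\int_0^ms^{p-1}M(s)\,ds=(2n)^np\int_0^\infty\sigma^{p-1}(\sigma')^{n+1}\,dx=E_p(\us).
\end{equation}
By Theorems \ref{polya} and \ref{growth},
\begin{equation}\label{chain}
|\Om_s|\le\omega_n\tau(\Om_s)^{2n}\le|\Os|e^{-x(s)}=|\{\us<-s\}|,
\end{equation}
which is \eqref{comp}. If $u$ is radial on a ball about $0$, then $\us=u$ by \eqref{radial}. By affine invariance, equality holds whenever $\Om=\{q<1\}$ and $u$ is a function of $q$.

\step2 Suppose that equality holds in \eqref{chain} for all $s\in(0,m)$. We show that the sets $\Om_s$ form a locally Lipschitz family of ellipsoids.

By Theorem \ref{polya}, $\Om_s$ is dense in an ellipsoid $Q_s$. Then $Q_s\subset\{u\le-s\}$, and $u<-s$ in $Q_s$ by the maximum principle. Hence
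$$\Om_s=Q_s=\{\langle H_s(z-c_s),z-c_s\rangle<1\},\qquad\log\det H_s=x(s)+\text{const}.$$
The support function $\re\langle c_s,\xi\rangle+\langle H_s^{-1}\xi,\xi\rangle^{1/2}$ of $Q_s$ is non-increasing in $s$. Comparing its values at $\pm\xi$, we find for $a<b$ that $H_a\le H_b$ and
$$|\re\langle c_b-c_a,\xi\rangle|\le\langle H_a^{-1}\xi,\xi\rangle^{1/2}-\langle H_b^{-1}\xi,\xi\rangle^{1/2}.$$
Also $\operatorname{tr}\big(H_a^{-1}(H_b-H_a)\big)\le e^{x(b)-x(a)}-1$. Since $x$ is locally Lipschitz on $(0,m)$, so are $H_s$ and $c_s$.

\step3 We show that these ellipsoids are concentric and homothetic. Fix $s$ at which $H_s,c_s$ are differentiable and $M$ is continuous. After an affine change of variables, $H_s$ is the identity and $c_s=0$. Then
$$\langle H_{s+t}(z-c_{s+t}),z-c_{s+t}\rangle=|z|^2+2t\nu(z)+o(t),$$
where $\nu(z)=\frac12\langle H'_sz,z\rangle-\re\langle c'_s,z\rangle$. Since the ellipsoids decrease, $\nu\ge0$ on $\p B_1$. Its average is
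\begin{equation}\label{mean}
\fint_{\p B_1}\nu=\frac{\operatorname{tr}H_s'}{2n}=\frac{x'(s)}{2n}=M(s)^{-1/n}.
\end{equation}
Let $w=u+s\in\PSH(B_1)$. If $|\theta|=1$, $\kappa>0$ and $\kappa\nu(\theta)<1$, then $(1-\eps)\theta\in Q_{s+\kappa\eps}$ for small $\eps>0$. This means that $w((1-\eps)\theta)<-\kappa\eps$. By Fatou's lemma and Green's formula,
$$\fint_{\p B_1}\frac1\nu\le\lim_{\eps\to0}\fint_{\p B_1}\frac{-w((1-\eps)\theta)}{\eps}=\int_{B_1}dd^cw\wedge(dd^cg)^{n-1},$$
where $g=\frac12(|z|^2-1)$ has Monge-Amp\`ere mass $1$ in $B_1$. By Cegrell's inequality \cite[Corollary 5.6]{Ce04}, the last integral is at most
$$\Big(\int_{B_1}(dd^cw)^n\Big)^{\frac1n}\Big(\int_{B_1}(dd^cg)^n\Big)^{\frac{n-1}n}=M(s)^{1/n}.$$
Together with \eqref{mean}, this gives $\fint\nu\cdot\fint\nu^{-1}\le1$. By the Cauchy-Schwarz inequality, $\nu$ is constant on the sphere. That is, $c_s'=0$ and $H_s'$ is a multiple of $H_s$.

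This conclusion is affinely invariant and holds for almost every $s$. Hence $c_s$ and $(\det H_s)^{-1/n}H_s$ are constant. All the sets $\Om_s$, and their union $\Om$, are therefore sublevel sets of a single $q$, and $u$ is a function of $q$. \hfill$\square$

\medskip

Integrating \eqref{comp}, we obtain for every non-decreasing $C^1$ function $\Phi\ge0$
\begin{equation}\label{Phi}
\int_\Om\Phi(-u)\le\int_{\Os}\Phi(-\us)=|\Os|\int_0^\infty\Phi(\sigma(x))e^{-x}\,dx.
\end{equation}
If $\Phi'>0$ on $(0,\infty)$, equality in \eqref{Phi} forces equality in \eqref{comp} for almost every $s$, and then for every $s$ by right continuity. Taking $\Phi(s)=s^r$, $r\ge1$, we see that the best constant in the Sobolev type inequality $\|u\|_{L^r}\le CE_1(u)^{1/(n+1)}$ of \cite{WWZ} on the ball is the one for radial functions.

Let $\Ca(K,\Om)$ be the supremum of $\int_K(dd^cv)^n$ over pluri-subharmonic $v$ in $\Om$ with $-1\le v\le0$.

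\begin{cor}\label{BM}
If $u\in\PSH(\Om)$ and $\int_\Om(dd^cu)^n\le1$, then for $s>0$ and $0<\gamma<2n$,
\begin{equation}\label{BMeq}
|\{u<-s\}|\le|\Os|e^{-2ns},\qquad\int_\Om e^{-\gamma u}\le\frac{2n}{2n-\gamma}|\Os|.
\end{equation}
For every compact set $K\subset\Om$,
\begin{equation}\label{cap}
|K|\le|\Os|\exp\big(-2n\Ca(K,\Om)^{-1/n}\big).
\end{equation}
All the constants are optimal when $\Om$ is a ball.
\end{cor}

\begin{proof}
If $M\le1$, then $x(s)\ge2ns$, and \eqref{BMeq} follows from \eqref{comp} and \eqref{Phi}. Let $K^\eps$ be the closed $\eps$-neighbourhood of $K$. Its relative extremal function lies in $\PSH(\Om)$ and has mass $\Ca(K^\eps,\Om)$. Apply \eqref{comp} to this function, and let $s\to1$ and then $\eps\to0$. This gives \eqref{cap}. On $B_1$, concentric balls give equality in \eqref{cap}, and the functions $\max\{\log|z|,-T\}$, $T\to\infty$, show that \eqref{BMeq} is sharp.
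\end{proof}

On the ball, \eqref{cap} says that concentric balls have the least capacity among sets of given volume. It removes the factor $e^{1+\frac12+\dots+\frac1n}$ from \cite[Theorem 1.3]{DWWZ}, which in turn improved \cite{ACKPZ}.

We also obtain the complex analogue of Talenti's theorem \cite{Ta}. Given $0\le f\in L^1(\Om)$, let $f^*$ be the radially decreasing rearrangement of $f$, extended by zero. Let $F(t)$ be its integral over the ball of volume $t$ about $0$. By \eqref{radial},
$$v(z)=-\frac1{2n}\int_{\omega_n|z|^{2n}}^{|\Os|}F(t)^{1/n}\,\frac{dt}t$$
is the radial solution of $(dd^cv)^n=f^*dV$ in $\Os$ with zero boundary values.

\begin{cor}
If $u\in\PSH(\Om)$ and $(dd^cu)^n=f\,dV$, then $|\{u<-s\}|\le|\{v<-s\}|$ for all $s>0$. In particular $\|u\|_{L^\infty}\le-v(0)$.
\end{cor}

\begin{proof}
By \eqref{chain}, $M(s)\le F(|\Om_s|)\le F(|\Os|e^{-x(s)})$. So \eqref{sigma} gives $2n\sigma'(x)\le F(|\Os|e^{-x})^{1/n}$. Integrating, we get $\us\ge v$, and \eqref{comp} applies.
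\end{proof}

If $f\in L^1(\log L)^r$ with $r>n$, then $F(t)\le C|\log t|^{-r}$ for small $t$, and $v(0)$ is finite. Thus the last bound is a sharp form of Ko\l odziej's $L^\infty$-estimate \cite{K98}.

\section{Proof of Theorem \ref{main}}

We treat all the energies $E_p$ together. Put $\beta=\frac{n+p}n$ and
\begin{align*}
\alpha_{n,p}&=2n\,p^{\frac1n}\Big(\frac{n+1}{n+p}\Big)^{\frac{n+1}n},&C_{n,p}&=\mn&&\text{if }p\ge1,\\
\alpha_{n,p}&=2n,&C_{n,p}&=\frac{4n}{p}(2\beta)^{n+1}&&\text{if }0<p<1.
\end{align*}

\begin{theo}\label{MTp}
Let $p>0$. For every $u\in\PSH(\Om)$ with $E_p(u)<\infty$,
\begin{equation}\label{MTpeq}
\int_\Om\exp\Big(\alpha_{n,p}\frac{(-u)^{\beta}}{E_p(u)^{1/n}}\Big)\le C_{n,p}|\Os|.
\end{equation}
The coefficient $\alpha_{n,p}$ is optimal on every $\Om$. If $p\ge1$, equality holds if and only if $\Om=\{q<1\}$ is an ellipsoid and $u$ is a positive multiple of $-y(-n\log q)^{\frac{n+1}{n+p}}$ for a Carleson-Chang function $y$.
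\end{theo}

For radial functions and $p\ge1$, the substitution in Step 1 and the coefficient $\alpha_{n,p}$ appear in \AA hag and Czy\.z \cite{AC}. Step 2 adapts Garsia's proof of Moser's lemma, as presented in \cite{Ad}.

\begin{proof}
By homogeneity we may assume $E_p(u)=1$.

\step1 Let $p\ge1$, and define $y\ge0$ by $y^{\frac{n+1}n}=\alpha_{n,p}\sigma^\beta$. By \eqref{Ep}, $\int_0^\infty(y')^{n+1}dx=1$. By \eqref{Phi} and \eqref{moser},
$$\int_\Om e^{\alpha_{n,p}(-u)^\beta}\le|\Os|\int_0^\infty e^{y^{\frac{n+1}n}-x}\,dx\le\mn|\Os|.$$
If equality holds, then $y$ is a Carleson-Chang function. Also, by Theorem \ref{sym}, $\Om=\{q<1\}$ and $u=-\sigma(-n\log q)$.

Conversely, let $y$ be a Carleson-Chang function. By maximality $y'\ge0$ and $\int(y')^{n+1}=1$. H\"older's inequality gives $y(x)^{\frac{n+1}n}=o(x)$ as $x\to\infty$. The Euler-Lagrange equation is
$$y'(x)^n=\lambda\int_x^\infty y(\xi)^{\frac1n}e^{y(\xi)^{\frac{n+1}n}-\xi}\,d\xi,\qquad\lambda>0.$$
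So $y'$ is decreasing and decays exponentially, and $y$ is concave and bounded. The same is true of $y^{\frac{n+1}{n+p}}$, since $p\ge1$. Therefore $-y(-n\log q)^{\frac{n+1}{n+p}}$ belongs to $\PSH(\{q<1\})$, and it gives equality in both inequalities above.

\step2 Let $0<p<1$. Put $S(t)=\sigma(2nt)$ and $D(t)=t-S(t)^\beta$. By \eqref{Ep},
$$N(t):=p\int_0^tS^{p-1}(S')^{n+1}=p\int_0^{S(t)}r^{p-1}M(r)\,dr\le1.$$
Both $r^{p-1}$ and $M$ are non-increasing, so Chebyshev's and H\"older's inequalities give
\begin{equation}\label{N}
N(t)\ge S(t)^{p-1}\int_0^{S(t)}M=S(t)^{p-1}\int_0^t(S')^{n+1}\ge\frac{S(t)^{n+p}}{t^n}.
\end{equation}
In particular $D\ge0$. Let $A=C_{n,p}/4>1$. We claim that
\begin{equation}\label{level}
|\{D\le\lambda\}|\le4A\lambda\qquad\forall\ \lambda>0.
\end{equation}
Suppose $2A\lambda\le t_1<t_2$ and $D(t_i)\le\lambda$. It suffices to show that $d:=t_2-t_1\le2A\lambda$, and we may assume $d\ge2\lambda$. Write $s_i=S(t_i)$. By \eqref{N}, $N(t_1)\ge(1-\lambda/t_1)^n\ge1-n\lambda/t_1$. Hence
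$$\frac{n\lambda}{t_1}\ge N(t_2)-N(t_1)\ge p\,s_2^{p-1}\frac{(s_2-s_1)^{n+1}}{d^n}.$$
On the other hand,
$$\frac d2\le d-\lambda\le s_2^\beta-s_1^\beta\le\beta s_2^{\beta-1}(s_2-s_1).$$
Since $p-1-(n+1)(\beta-1)=-\beta$ and $s_2^\beta\le t_2$, these two inequalities give $d\le A\lambda t_2/t_1\le A\lambda+d/2$. This proves \eqref{level}. By \eqref{Phi}, the left hand side of \eqref{MTpeq} is at most
$$2n|\Os|\int_0^\infty e^{-2nD(t)}\,dt=(2n)^2|\Os|\int_0^\infty|\{D\le\lambda\}|\,e^{-2n\lambda}\,d\lambda\le4A|\Os|.$$

\step3 We show that $\alpha_{n,p}$ is optimal. Choose a ball $a+B_r\subset\Om$, and let $G$ be the pluricomplex Green function of $\Om$ with pole $a$. It is continuous up to the boundary, vanishes there \cite{De87}, and satisfies $G\le\log(|z-a|/r)$ in the ball. Let
$$u=-\min\{-G,T\}^\gamma,\qquad\gamma=\min\Big\{1,\frac{n+1}{n+p}\Big\}.$$
By \eqref{radial}, $E_p(u)=p\gamma^{n+1}T$ if $p\ge1$, and $E_p(u)=T^p$ if $p<1$. In both cases the exponent in \eqref{MTpeq} equals $2nT$ on $a+B_{re^{-T}}$. If $\alpha_{n,p}$ is multiplied by $1+\eps$, the integral is therefore at least $\omega_nr^{2n}e^{2n\eps T}$, which is unbounded as $T\to\infty$.
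\end{proof}

\noindent{\it Proof of Theorem \ref{main}.} Inequality \eqref{MT} and assertions (1) and (2) are the case $p=1$ of Theorem \ref{MTp}.

\medskip\noindent{\it Proof of (3).} For large $L$ let
\begin{gather*}
u=\max\Big\{\log|z_1\cdots z_n|,\ \frac2L\max_j\log|z_j|-2,\ -1\Big\},\\
\Om=\{u<0\}=\{|z_1\cdots z_n|<1,\ \max_j|z_j|<e^L\}.
\end{gather*}
Then $u\in\PSH(\Om)$, and $u$ is a convex function of $(\log|z_1|,\dots,\log|z_n|)$. Its total Monge-Amp\`ere mass in $\C^n$ is $n!$ times the volume of the gradient image. That image is the convex hull of $0$, $(1,\dots,1)$ and the points $\frac2Le_j$, where $e_1,\dots,e_n$ is the standard basis of $\R^n$. Hence
$$E_1(u)\le\int_{\C^n}(dd^cu)^n=n(2/L)^{n-1}\to0\qquad\text{as }L\to\infty.$$
For $0<r\le1$ and $\ell>0$, integration in polar coordinates gives
$$\big|\{|z_1\cdots z_n|\le r,\ \max_j|z_j|\le e^\ell\}\big|=\pi^nr^2\sum_{j=0}^{n-1}\frac{(2n\ell-2\log r)^j}{j!}.$$
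The set $\{u=-1\}$ corresponds to $r=e^{-1}$ and $\ell=L/2$. So $|\{u=-1\}|/|\Om|\to2^{1-n}e^{-2}$, and for every $\alpha>0$,
$$\frac1{|\Om|}\int_\Om\exp\big(\alpha(-u)^{\frac{n+1}n}E_1(u)^{-\frac1n}\big)\to\infty.$$

\medskip\noindent{\it Proof of (4).} Write $\Om=\{\phi_1<0\}$, where $\phi_1$ is the logarithm of the Minkowski function, and let $\phi_0=\log|z|$. Then $\phi_1$ is pluri-subharmonic, $|\phi_1-\phi_0|\le C_0$ for some $C_0$, and $V_{\bar\Om}=\phi_1^+$. Since $r\bar\Om\subset\Om$ for $r<1$, we have $\tau(\bar\Om)=\tau(\Om)$. After a dilation this number is $1$, so that $I(\phi_1^+)=I(\phi_0^+)$ by \eqref{rumely}.

For large $T$ put $\delta=T^{-3/4}$, $a=1+\delta$, $b=1-\delta$, and
$$u_i=\max\{a\phi_i,\ b\phi_0-\delta T,\ -T\},\qquad i=0,1.$$
Since $\delta T\to\infty$, we have $u_i=a\phi_i$ on $\{\phi_0\ge-T/4\}$, while
$$u_0=u_1=\max\{b\phi_0-\delta T,-T\}\qquad\text{on }O:=\{\phi_0<-3T/4\}.$$
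Thus $u_i\in\PSH(\{\phi_i<0\})$ and $u_i/a\in\mathcal L^+$. By \eqref{I}, the energy of $u_i$ on $\{\phi_i<0\}$ is $(n+1)a^{n+1}\big(I(\phi_i^+)-I(u_i/a)\big)$. Subtracting, we get
$$E_1(u_1)-E_1(u_0)=\sum_{j=0}^n\int_{\C^n}(u_0-u_1)(dd^cu_0)^j\wedge(dd^cu_1)^{n-j}.$$
Each measure here has total mass $a^n$, of which $b^n$ lies in $O$. The integrand vanishes on $O$ and is bounded by $2C_0$. So the difference is $O(\delta)$.

As a function of $\log|z|$, $u_0$ has slope $b$ on $(-T,-T/2)$ and slope $a$ on $(-T/2,0)$. Hence
$$E_1(u_1)=\frac T2(a^{n+1}+b^{n+1})+O(\delta)=T+o(1).$$
Since $u_1=-T$ on $B_{e^{-T}}$, the left hand side of \eqref{MT} for $u_1$ is at least
$$\omega_ne^{-2nT}\exp\big(2nT^{\frac{n+1}n}(T+o(1))^{-\frac1n}\big)=\omega_n+o(1).$$
As $|\Os|=\omega_n$, this completes the proof. \hfill$\square$

\begin{rem}
Every function in Cegrell's class $\mathcal E_p(\Om)$ is a decreasing limit of functions in $\PSH(\Om)$ whose energies $E_p$ converge to its own (see \cite[proof of Theorem 3.1]{AC}). By Fatou's lemma, \eqref{MT} and \eqref{MTpeq} hold for all nonzero $u\in\mathcal E_1(\Om)$ and $u\in\mathcal E_p(\Om)$ respectively.
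\end{rem}

\begin{rem}
We have not determined the exact supremum in \eqref{MT} on an individual domain other than an ellipsoid, nor whether it is attained there. When $n=1$, Moser's bound $\mathfrak m_1|\Om|$ is at least as good as \eqref{MT}; assertion (3) shows that this is special to dimension one. For $0<p<1$ we do not claim that the explicit constant $C_{n,p}$ is optimal, although by Theorem \ref{sym} the best constant is the one for radial functions on the ball.
\end{rem}

\end{document}
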